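\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rema}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}\newcommand{\ft}{\mathfrak t}
\newcommand{\fb}{\mathfrak b}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}\newcommand{\la}{\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\End}{End}
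\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Irreducibility of degenerate principal series]{An irreducibility criterion for the degenerate principal series of real semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected semisimple Lie group with finite center, $P=LN$ any parabolic subgroup, and $\sigma$ any finite dimensional irreducible representation of $L$. We define an explicit rational function $R(P,\sigma)$ of a variable $v$, a sum over real Bruhat cells, and prove that $\Ind_P^G\sigma$ is irreducible if and only if $R(P,\sigma)R(\bar P,\sigma)\to1$ as $v\to\infty$. Nothing is assumed about the real form, the $K$-multiplicities or the infinitesimal character. For regular dominant parameters and orientable $G/P$ the criterion becomes the vanishing of one explicit integer. For the scalar series the same function gives the points where the Knapp--Stein operator degenerates, and the dimension of the commuting algebra of $L^2(G/P)$.
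\end{abstract}
\maketitle

\section{Introduction}

This paper is about the reducibility of the representations $I(P,\sigma)=\Ind_P^G\sigma$ of a real semisimple group $G$, induced from a finite dimensional irreducible representation $\sigma$ of a parabolic subgroup $P=LN$. We give one necessary and sufficient condition, valid for all $G$, $P$ and $\sigma$.

Our starting point is the work of Zhang \cite{Z2} on Hermitian groups and Heisenberg parabolic subgroups. There the $K$-types have multiplicity one, and the reduction points are read off from the action of the Lie algebra on each $K$-type. Multiplicity one is also behind the results for light cones \cite{HT} and for abelian nilradicals \cite{Sa,Z1,MS}. When multiplicities occur, each family has needed a computation of its own; see \cite{Z3,FHWZ,vH} for other Heisenberg parabolic subgroups.

General criteria are known for two neighboring problems: for representations induced from minimal or cuspidal parabolic subgroups \cite{Ko,KS,SV}, and for generalized Verma modules \cite{JJ}. For the degenerate series there are sufficient conditions for irreducibility \cite{JC,Re}. If $G$ is linear, any single $I(P,\sigma)$ can be decomposed by the Kazhdan--Lusztig--Vogan recursion \cite{LV}. We know of no closed criterion for general $P$.

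Our criterion uses the rational function
$$
R(P,\sigma)=v^{\eps(N)+n(\la)}\sum_y z_y(v)\,v^{-\eps(y)}\,p_y(v)
$$
of Definition \ref{def-R}. The sum runs over certain double cosets $PyP$. The $z_y$ are coefficients of a product in the Hecke algebra of the integral Weyl group, and they do not depend on the real form. The real form enters through the range of $y$, through parity counts $\eps$ of real roots, and through Molien series $p_y$ of compact groups. We prove the following.
\begin{itemize}
\item $I(P,\sigma)$ is irreducible if and only if $R(P,\sigma)R(\bar P,\sigma)\to 1$ as $v\to\infty$ (Theorem \ref{main}). Singular and non-integral infinitesimal characters and non-linear groups are included.
\item For regular dominant parameters and orientable $G/P$ this is equivalent to $\eps(N)+c=0$, where $c$ is an explicit sum of quotients of Weyl dimensions (Theorem \ref{regular}).
\item For the scalar series the degree of $R(P,\sigma)R(\bar P,\sigma)$ gives the depth of the Jantzen filtration. Its limit at the origin gives the dimension of the commuting algebra of $L^2(G/P)$ (Theorem \ref{scalar}).
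\end{itemize}
Outside the regular dominant range the answer is a finite formula, not a list of points. We do not determine the full composition series.

The proof uses the weights of mixed Hodge modules on the flag variety \cite{BB3,DV1,DV2}. The simple modules are almost orthonormal for a graded Euler form, so irreducibility can be read off from two norms. This way of recognizing a canonical basis is due to Kashiwara and Lusztig; see \cite{L2}. The main work is to compute the two norms. We do this by proving analogues, for weights, of the Gindikin--Karpelevich product formula and of the Bruhat--Mackey formula. No Kazhdan--Lusztig--Vogan polynomials appear.

Section 2 defines $R(P,\sigma)$. Section 3 collects the facts on Hodge modules and introduces the Euler form. Section 4 computes the intertwining functors on the open $K_\C$-orbit, and Section 5 proves the criterion. Reduction points and complementary series are the subject of Section 6. Section 7 evaluates the formula in some cases.

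\subsection*{Notation}
\begin{enumerate}
\item $P_0=M_0A_0N_0\subset P=MAN=LN$, parabolic subgroups; $\bar P$, the opposite of $P$.
\item $\Phi\supset\Phi_0,\Phi_L,\Phi_N$, the roots of $G$, $M_0$, $L$, $N$.
\item $W$, $W_L$, $W_\fa$, $W(\la)$, the Weyl groups of $\Phi$ and $\Phi_L$, and the restricted and integral Weyl groups.
\item $\la$ and $V$, the infinitesimal character and the highest weight space of $\sigma$.
\item $Q_0\subset Q_L\subset\cB$, the open subsets of the flag variety attached to $P_0$ and $P$.
\item $h_w,t_w$, the intertwining functors; $\cM_\la$, the graded Grothendieck group.
\end{enumerate}

\section{Preliminaries}

\subsection{The induced representations $I(P,\sigma)$}
Let $G$ be a connected semisimple Lie group with finite center, $\theta$ a Cartan involution and $K=G^\theta$. Fix a minimal parabolic subgroup $P_0=M_0A_0N_0$ and a Cartan subalgebra $\ft$ of $\mathfrak m_0$. Put $\fh=(\ft+\fa_0)_\C$ and $T=Z_K(\fh)$. Let $\Phi$ be the root system of $\fh$, and $\Phi^+$ a positive system containing the roots of $N_0$. We write $W$, $\ell$, $\rho$ for the Weyl group, the length function and the half sum of positive roots. The restricted Weyl group $W_\fa$ is identified with the group of $w\in W$ which commute with $\theta$ and preserve $\Phi_0^+$. Its elements have representatives in $K$. A root is \emph{real} if it vanishes on $\ft$.

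Let $P=LN\supset P_0$, and let $\sigma$ be a finite dimensional irreducible representation of $L=MA$. Let $\la\in\fh^*$ be its infinitesimal character, taken strictly dominant for $\Phi_L^+$. The highest weight space $V$ of $\sigma$ is an irreducible $T$-module, of dimension one if $G$ is linear. We denote by $I(P,\sigma)$ the Harish-Chandra module of the normalized induced representation. Its composition factors depend only on $(L,\sigma)$. Put
$$
\Phi(\la)=\{\alpha:\ip\la{\alpha^\vee}\in\Z\},\qquad W(\la)=\{w:w\la-\la\in\Z\Phi\},
$$
and let $n(\la)$ be the number of positive roots orthogonal to $\la$. The group $W(\la)$ is the Weyl group of $\Phi(\la)$, and it contains $W_L$.

\subsection{The exponents $\eps$}
Let $\alpha$ be a real root. Choose a root vector $X\in\fg$ such that $X,-\theta X,\alpha^\vee$ is an $\mathfrak{sl}_2$-triple, and put $m_\alpha=\exp\pi(X+\theta X)\in T$. The operator $m_\alpha+m_\alpha^{-1}$ on $V$ commutes with $T$. So the eigenvalues of $m_\alpha$ on $V$ lie in $\{\zeta,\zeta^{-1}\}$ for a root of unity $\zeta$. Let $\rho_\alpha=\frac12\sum\ip\beta{\alpha^\vee}\in\Z$, the sum being over the roots $\beta$ whose restriction to $\fa_0$ is a positive multiple of $\alpha$. Define
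\begin{equation}\label{eps}
\eps_\alpha=[\omega\zeta=1]+[\omega\zeta^{-1}=1]-[\omega^2=1],\qquad \omega=e^{\pi i(\ip\la{\alpha^\vee}-\rho_\alpha)},
\end{equation}
where a bracket is $1$ if the condition holds and $0$ if not. Then $\eps_{-\alpha}=\eps_\alpha$. For linear $G$ we have $\eps_\alpha=0$ if $\alpha$ is not integral; otherwise $\eps_\alpha=1$ if the parity condition of \cite{SV} holds and $\eps_\alpha=-1$ if it fails. For $w\in W_\fa$ put
$$
\eps(w)=\eps(w,\sigma)=\sum_{\alpha>0\ \mathrm{real},\ w\alpha<0}\eps_\alpha,\qquad
\eps(N)=\sum_{\alpha\in\Phi_N\ \mathrm{real}}\eps_\alpha .
$$

\subsection{The function $R(P,\sigma)$}
Consider the Hecke algebra of the Coxeter group $W(\la)$ over $\mathbb Q(v)$, with standard basis $t_w$ and relations $(t_s-v)(t_s+v^{-1})=0$. In this subsection lengths are taken in $W(\la)$. Let $x\in W(\la)$ be the shortest element such that $x\la$ is dominant for $\Phi(\la)^+$, and let $W_{x\la}$ be the stabilizer of $x\la$. We have two idempotents
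$$
e_L=\frac{\sum_{w\in W_L}(-v)^{-\ell(w)}t_w}{\sum_{w\in W_L}v^{-2\ell(w)}},\qquad
e=\frac{\sum_{w\in W_{x\la}}v^{\ell(w)}t_w}{\sum_{w\in W_{x\la}}v^{2\ell(w)}}.
$$
They satisfy $t_se_L=-v^{-1}e_L$ and $t_se=ve$ for the simple reflections of the respective groups. Define $z_y\in\mathbb Q(v)$ by
\begin{equation}\label{z}
z:=e_L\,t_{x^{-1}}\,e\,t_x\,e_L=\sum_y z_y\,e_Lt_ye_L,
\end{equation}
where $y$ runs over the shortest representatives of $W_L\backslash W(\la)/W_L$.

Suppose that such a $y$ lies in $W_\fa$. Then $L_y=L\cap yLy^{-1}$ is a standard Levi subgroup, and $T$ meets every component of $K_y=K\cap L_y$. The $T$-module
$$
\eta_y=\Hom(V,\,yV\otimes e^{\la-y\la})
$$
comes from a representation of the component group of $K_y$; see the proof of Proposition \ref{mackey}. Put
$$
p_y=(1-v^{-2})^{\dim\ft}\sum_{w\in W_{L_y}}v^{-2\ell(w)}\ \sum_{k\ge0}\dim\big(S^k(\fk_y)\otimes\eta_y\big)^{K_y}v^{-2k}.
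$$
This is a rational function. As $v\to\infty$ it tends to $1$ if $yV\otimes e^{\la-y\la}\cong V$, and to $0$ otherwise.

\begin{defi}\label{def-R}
We set
$$
R(P,\sigma)=v^{\eps(N)+n(\la)}\sum_{y\in W_\fa}z_y\,v^{-\eps(y)}\,p_y ,
$$
summed over the representatives $y$ in \eqref{z} which lie in $W_\fa$. The function $R(\bar P,\sigma)$ is defined in the same way from the positive system $\Phi_L^+\cup-\Phi_N$.
\end{defi}

\section{Hodge modules on the flag variety and the Euler form}

In Sections 3 and 4 the weight $\la$ is real, that is, it lies in the real span of $\Phi$.

\subsection{Known facts}
Let $\cB$ be the flag variety of $\fg_\C$. Its base point is the Borel subalgebra containing $\fh$ with roots $-\Phi^+$, and it lies in the open $K_\C$-orbit $Q_0$. Let $\cD_\la$ be the sheaf of twisted differential operators which, for integral $\la$, acts on $\cO(\la-\rho)$. We use the following facts. For localization and intertwining functors see \cite{BB1,BB2,Mi}, and for their lifts to Hodge modules see \cite{DV1,DV2,DM}.

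\smallskip
(A) Every simple $K_\C$-equivariant $\cD_\la$-module $C$ is the minimal extension of an irreducible equivariant connection $\tau$ on an orbit. It underlies a pure complex Hodge module, unique up to tensoring with a one dimensional Hodge structure. Pure modules are semisimple.

Unless we say otherwise, simple modules are given weight $0$. Let $\cM_\la$ be the $\mathbb Q(v)$-space with basis $\{C\}$. A complex of mixed Hodge modules with equivariant constituents has a class in $\cM_\la$, in which a copy of $C$ of weight $i$ counts as $v^iC$. We use the same letter for an object and its class. The class $j_!\tau-C$ has coefficients in $v^{-1}\Z[v^{-1}]$. Hermitian duality $\mathbb D$ fixes each $C$, inverts $v$, and exchanges $!$ and $*$. Tensoring with $\cO(\mu)$, $\mu\in\Z\Phi$, identifies $\cM_\la$ with $\cM_{\la+\mu}$. We call this \emph{translation}.

\smallskip
(B) Let $p_1,p_2$ be the projections to $\cB$ of the variety of pairs in relative position $w$. Pull back by $p_2$, normalized to preserve degrees and weights, and tensor with the homogeneous line bundle which changes the twist to $w\la$. Applying $p_{1!}$ gives the intertwining functor $h_w$, and applying $p_{1*}$ gives $t_w$. Both are compatible with translation, and both are multiplicative when lengths add. Moreover $t_w=h_{w^{-1}}^{-1}=\mathbb Dh_w\mathbb D$.

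\smallskip
(C) Let $s$ be a simple reflection of $W$. If its root is not integral, then $h_s=t_s$. If it is integral, call $C$ \emph{$s$-smooth} if it is, up to a line bundle, a pullback along the $\mathbb P^1$-fibration $\pi_s$. The operator $1-vh_s$ is induced by $\pi_s^*\pi_{s!}$. So its image lies in the span of the $s$-smooth modules, and $h_s=-v$ on that span. In the same way $\sum_{w\in W_L}(-v)^{\ell(w)}h_w$ is induced by $\pi^*\pi_!$, where $\pi$ is the projection to the variety of parabolic subalgebras conjugate to $\bar\fp_\C$.

\smallskip
(D) Let $\la$ be dominant. Then $\Gamma$ is exact, and $\Gamma(C)=0$ if and only if $C$ is $s$-smooth for a simple reflection $s$ fixing $\la$. The other $C$ are called \emph{relevant}. They correspond bijectively, under $\Gamma$, to the irreducible Harish-Chandra modules with infinitesimal character $\la$. For arbitrary $\la$ and a complex $\cF$ of $\cD_\la$-modules,
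\begin{equation}\label{RG}
R\Gamma(h_w\cF)\cong R\Gamma(\cF)\quad\text{if $w\la$ is dominant}.
\end{equation}

\begin{lemma}\label{hecke}
The operators $t_w$, $w\in W(\la)$, define an action on $\cM_\la$ of the Hecke algebra of $W(\la)$. If $d\in W$ is positive on $\Phi(\la)^+$, then $t_{d^{-1}}t_d=1$ on $\cM_\la$, and $t_{dw}=t_dt_w=t_{dwd^{-1}}t_d$ for $w\in W(\la)$.
\end{lemma}
\begin{proof}
This is standard; cf.\ \cite{LY}. A non-integral $t_s$ has square $1$. So it satisfies $t_st_w=t_{sw}$ and $t_wt_s=t_{ws}$ regardless of lengths. Every step in a reduced word for $d$ is non-integral, and this gives the second claim. Each simple root of $\Phi(\la)^+$ is carried to a simple root of $\Phi^+$ by such a $d$. The first claim now follows from (B) and (C).
\end{proof}

\subsection{The Euler form}
For a complex $U$ of mixed Hodge structures put
$$
\chi(U)=\sum_{i,k}(-1)^i\dim\Gr^W_kH^i(U)\,v^{-k}.
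$$
Let $S\subset K$ be a closed subgroup and $\eta$ a representation of $S/S^0$. The fibration $K_\C/S_\C\to BS$ has the connected group $K_\C$ as fiber. The cohomology of $BS$ is even and pure, with $H^{2k}(BS,\eta)=(S^k(\mathfrak s)\otimes\eta)^S$. Hence
\begin{equation}\label{molien}
\chi H^*(K_\C/S_\C,\eta)=\chi H^*(K_\C)\sum_k\dim(S^k(\mathfrak s)\otimes\eta)^Sv^{-2k}.
\end{equation}
Define a bilinear form on $\cM_\la$ by
$$
(\cF,\cF')=\chi\Ext^*(\cF,\mathbb D\cF')\big/\chi H^*(Q_0),
$$
where $\Ext$ is taken in the non-equivariant derived category of $\cD_\la$-modules.

\begin{lemma}\label{form}
\begin{enumerate}
\item The classes $j_!\tau$ form an orthogonal basis. If $\tau$ lives on $Q_0$, then $(\cF,j_!\tau)$ is the coefficient of $\tau$ in $\cF|_{Q_0}$.
\item We have $(C,C')=\delta_{CC'}+O(v^{-1})$. In particular the form is positive definite for large $v$.
\item The adjoint of $t_w$ is $t_{w^{-1}}$.
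\item Let $\la$ be dominant, and let $e$ be the idempotent of its stabilizer. Suppose that $X=\sum a_CC$, with $a_C=n_Cv^i+O(v^{i-1})$ for all relevant $C$. Then
$$
(X,eX)=v^{2i}\sum_{C\ \mathrm{relevant}}n_C^2+O(v^{2i-1}).
$$
\end{enumerate}
\end{lemma}
\begin{proof}
The group $\Ext^*(j_!\tau,j_*\tau')$ vanishes if $\tau$ and $\tau'$ live on different orbits. For a common orbit $O$ it is $H^*(O,\tau^*\otimes\tau')$. The stabilizer of a point of $O$ is the product of a unipotent group with $T'_\C$, where $T'$ is the centralizer in $K$ of a $\theta$-stable Cartan subalgebra. Since $T'$ acts trivially on $\ft'$, formula \eqref{molien} gives
$$
(j_!\tau,j_!\tau')=\delta_{\tau\tau'}(1-v^{-2})^{\dim\ft-\dim\ft'}.
$$
This proves (1), and (2) follows by (A). For (3) use
$$
\Ext^*(h_w\cF,\mathbb D\cF')=\Ext^*(\cF,t_{w^{-1}}\mathbb D\cF')=\Ext^*(\cF,\mathbb Dh_{w^{-1}}\cF').
$$

By (3), $e$ is an orthogonal projection. Its kernel is the sum of the images of $t_s-v$ over the simple $s$ fixing $\la$. By (C) and (D) this is the span of the irrelevant $C$. So the matrix $(C,eC')$, indexed by the relevant modules, is a Schur complement in the matrix of (2). It is therefore $1+O(v^{-1})$, and (4) follows.
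\end{proof}

\subsection{Realization of the induced representations}
The $K_\C$-orbit of $\bar\fp_\C$ is open in the partial flag variety. It is the affine variety $K_\C/(K\cap L)_\C$. Let $j:Q_L\to\cB$ be the inclusion of its preimage under $\pi$. Then $Q_L$ is a homogeneous bundle whose fiber is the flag variety $\cB_L$ of $L$.

Let $\la$ be strictly dominant for $\Phi_L^+$. Localization on $\cB_L$ matches the equivariant $\cD_\la$-modules $\cF$ on $Q_L$ with the Harish-Chandra modules $U$ of $L$ with infinitesimal character $\la$. The rule is $\Gamma(\cB_L,\cF|_{\cB_L})=U\otimes e^{-\rho_N}$, where $e^{\rho_N}=|\det\mathrm{Ad}_\fn|^{1/2}$. We have
\begin{equation}\label{realize}
R\Gamma(j_*\cF)=I(\bar P,U).
\end{equation}
Indeed, higher cohomology vanishes on the fiber and on the affine base. Restriction to the base fiber is $\bar\fp$-equivariant. By Frobenius reciprocity it gives a map to $I(\bar P,U)$, and on $K$-modules this map is the identity of $\Ind_{K\cap L}^KU$.

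For $U=\sigma$ the module $\cF$ is an irreducible connection, which we call $E=E(P,\sigma)$. For $P=P_0$ we have $Q_L=Q_0$; we write $j_0$ for $j$, and $\tau_\gamma$ for $E(P_0,\gamma)$. In general $E|_{Q_0}=\tau_\gamma$, where $\sigma$ is the Langlands quotient of $\Ind_{P_0\cap L}^L\gamma$. The representations $\sigma$ and $\gamma$ have the same $\la$ and the same $T$-module $V$, hence the same $\eps_\alpha$.

\section{Intertwining functors on the open orbit}

\subsection{Langlands exponents}
For an irreducible Harish-Chandra module $U$ with real infinitesimal character, let $\|U\|$ be the length of its Langlands exponent. The constituents of a standard module have exponents no longer than the inducing exponent \cite[Ch.~IV]{BW}. Hence
\begin{equation}\label{lang}
\|U'\|\le\|U\|\quad\text{for every constituent $U'$ of $I(\bar P,U)$}.
\end{equation}
The next lemma also holds for $L$, with the same proof.

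\begin{lemma}\label{exp}
Let $\la$ be regular and dominant.
\begin{enumerate}
\item If $w\in W$, then $|(w^{-1}\la)|_{\fa_0}|\le|\la|_{\fa_0}|$, with equality only if $w$ commutes with $\theta$.
\item We have $\|\Gamma(C)\|\le|\la|_{\fa_0}|$, with equality if and only if $C|_{Q_0}\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\fh'=(\ft'+\fa')_\C$ be a $\theta$-stable Cartan subalgebra, and let $\la'\in\fh'^*$ be conjugate to $\la$. It determines a Borel subalgebra $\fb'\supset\fh'$. Let $w'$ be the relative position of $\fb'$ and $\theta\fb'$, and let $\la^\dagger$ be the dominant conjugate of $\theta\la$. Then
$$
2|\la'|_{\fa'}|^2=|\la|^2-\ip{\la'}{\theta\la'}=|\la|^2-\ip\la{w'\la^\dagger}.
$$
The right side is strictly increasing in $w'$ for the Bruhat order, and $w'$ is largest on the dense orbit $Q_0$. So $|\la'|_{\fa'}|\le|\la|_{\fa_0}|$. The element $w'$ determines the action of $\theta$ on $\fh'$. Thus equality forces the conjugation from $(\fh',\la')$ to $(\fh,\la)$ to commute with $\theta$. Taking $\fh'=\fh$ gives (1).

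The module $\Gamma(C)$ is the Langlands quotient of a representation induced from a discrete series. Taking for $(\fh',\la')$ its parameter gives the inequality in (2). In the case of equality, $\Gamma(C)$ is the Langlands quotient of some $I(P_0,\gamma)$ where $\gamma$ has infinitesimal character $\la$. This quotient is the socle of $I(\bar P_0,\gamma)=\Gamma(j_{0*}\tau_\gamma)$. So equality holds exactly when $C$ is the minimal extension of some $\tau_\gamma$.
\end{proof}

\subsection{A product formula}
\begin{lemma}\label{rankone}
Let $s$ be a simple reflection of the Coxeter group $W_\fa$. Then $(h_sj_{0*}\tau_\gamma)|_{Q_0}$ is a connection, pure of weight $\eps(s,\gamma)$.
\end{lemma}
\begin{proof}
Let $L$ be the standard Levi subgroup attached to $s$. The computation takes place over $Q_L$, so we may work on $\cB_L$. There is at most one real root $\alpha\in\Phi_L^+$. Choose a generic $\Phi_0^+$-dominant $\mu\in i\ft^*$, and let $\xi\in\fa_0^*$ be the simple restricted root of $L$. As $r$ goes from $+\infty$ to $-\infty$, the weight $\mu+r\xi$ crosses the walls of $\Phi_L^+\setminus\Phi_0$ one at a time. This gives a factorization $s=y_2s'y_1$ in $W$ in which lengths add. Here $y_1$ comes from $r>0$ and $y_2$ from $r<0$. The factor $s'$ is the simple reflection coming from $\alpha$ at $r=0$, or $s'=1$ if there is no real root.

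Let $O$ be the orbit of the Borel subalgebra $\fb'$ attached to small $r>0$. Small $r<0$ gives the same orbit, since $s_\alpha$ has a representative in $K$. Suppose that, moving away from $r=0$, we reach the wall of a root $\beta$ with $\ip\mu\beta>0$. At that moment $\ip{\mu+r\xi}{\theta\beta}=2\ip\mu\beta>0$. So each step is a complex ascent: $p_1$ maps the preimage under $p_2$ of one orbit isomorphically onto the next orbit \cite{LV}. Consequently $t_{y_1^{-1}}$ carries $*$-extensions from $O$ to $*$-extensions from $Q_0$. Likewise $h_{y_2}$ carries $!$-extensions from $O$ to $!$-extensions from $Q_0$. Weights are unchanged, and the $T$-module on the fiber changes only by a character in $\Z\Phi$. In particular $h_{y_1}j_{0*}\tau_\gamma=j_{O*}\tau'$ with $\tau'$ of weight $0$.

It remains to show that $h_{s'}j_{O*}\tau'$ is the $!$-extension of a connection on $O$ of weight $\eps(s,\gamma)$. If $s'=1$, then $\fb'\cap\fl_\C$ is $\theta$-stable. So $O$ is closed and there is nothing to prove.

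Otherwise $\mu$ defines a $\theta$-stable parabolic subalgebra of $\fl_\C$. Its orbit is closed, and $O$ is open in a $\mathbb P^1$-bundle over that orbit, with fiber $\mathbb P^1\setminus\{q_+,q_-\}$. The stalk of $h_{s'}j_{O*}\tau'$ at $q\in\mathbb P^1$ is $R\Gamma_c(\mathbb P^1\setminus\{q\},j_{O*}\tau')[1]$, with weights lowered by $1$. For $q=q_\pm$ it vanishes, because $R\Gamma_c(\C,Rj_*\mathcal L)=0$ for every local system $\mathcal L$ on $\C^*$.

Let $q\ne q_\pm$. On the fiber, $\tau'$ is a sum of connections of rank one. They are generated by sections $u_+^pu_-^{k-p}$ of $\cO(k)$, where $u_\pm$ are linear forms vanishing at $q_\pm$. The element $m_\alpha$ acts by $\zeta'=e^{\pi i(2p-k)}$ or its inverse. So the monodromies at $q_\pm$ are $e^{\pi ik}\zeta'^{\pm1}$, up to inverting both. These two numbers are unchanged by translation. We may therefore compute them from $\tau_\gamma$, where $k=\ip{\la-\rho}{\alpha^\vee}$ and $\ip\rho{\alpha^\vee}=\rho_\alpha$. They are $a=\omega\zeta$ and $b=\omega\zeta^{-1}$, and the monodromy at $q$ is $(ab)^{-1}$.

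The cohomology of each summand is one dimensional and lies in degree $1$. If $a,b,ab\ne1$, it is intersection cohomology and has weight $1$. If $ab=1\ne a$, it is the stalk at $q$ and has weight $0$. If $a=1$ or $b=1$, it embeds in the space of residues at $q_\pm$ and has weight $2$. In all cases the weight is $1+\eps_\alpha$, by \eqref{eps}.
\end{proof}

\begin{prop}\label{GK}
Let $P=LN\supset P_0$, let $\cF$ be a simple equivariant module on $Q_L$, and let $w\in W$ be positive on $\Phi_L^+$. If $w\in W_\fa$ and $\cF|_{Q_0}=\tau_\gamma$, then
$$
(h_wj_*\cF)|_{Q_0}=v^{\eps(w,\gamma)}\tau_{w\gamma},\qquad (t_wj_!\cF)|_{Q_0}=v^{-\eps(w,\gamma)}\tau_{w\gamma}.
$$
If $w\notin W_\fa$ or $\cF|_{Q_0}=0$, both restrictions vanish.
\end{prop}
\begin{proof}
By duality it is enough to treat $h_wj_*\cF$. After a translation $w\la$ is regular and dominant. Then $\la$ is strictly dominant for $\Phi_L^+$, and $\cF$ corresponds to an irreducible module $U$. By \eqref{RG} and \eqref{realize}, $h_wj_*\cF$ is the localization of $I(\bar P,U)$. By \eqref{lang} and Lemma \ref{exp}, every constituent $U'$ satisfies
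$$
\|U'\|\le\|U\|\le|\la|_{\fa_0}|\le|(w\la)|_{\fa_0}|.
$$
The second inequality is strict if $\cF|_{Q_0}=0$, and the third is strict if $w\notin W_\fa$. Lemma \ref{exp}(2), applied to $w\la$, now gives the vanishing statement.

It follows that, for any class $\cF$ on $Q_L$, the restriction $(h_wj_*\cF)|_{Q_0}$ depends only on $\cF|_{Q_0}$. So in the remaining case we may replace $j_*\cF$ by $j_{0*}\tau_\gamma$. The modules $I(\bar P_0,\gamma)$ and $I(\bar P_0,w\gamma)=\Gamma(j_{0*}\tau_{w\gamma})$ have the same constituents. Hence the restriction is $v^{f(w,\gamma)}\tau_{w\gamma}$ for some integer $f(w,\gamma)$.

Write $w=w's$, where $s$ is simple in $W_\fa$ and lengths add. Let $L_s$ be the Levi subgroup of $s$. The functor $t_s$ commutes with $*$-extension from $Q_{L_s}$, hence so does its inverse $h_s$. Thus $h_sj_{0*}\tau_\gamma$ is the $*$-extension of a complex on $Q_{L_s}$. By Lemma \ref{rankone} this complex restricts to $v^{\eps(s,\gamma)}\tau_{s\gamma}$ on $Q_0$. Since $w'$ is positive on $\Phi^+_{L_s}$, the previous paragraph applies to it and gives
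$$
f(w,\gamma)=f(w',s\gamma)+\eps(s,\gamma).
$$
The function $\eps(w,\gamma)$ satisfies the same recursion, so $f=\eps$.
\end{proof}

\subsection{The opposite parabolic subgroup}
Let $u\in W_\fa$ be the element which carries $\Phi_L^+\cup-\Phi_N$ to $\Phi^+$. Put $P'=u\bar Pu^{-1}=L'N'\supset P_0$, $\sigma'=u\sigma$ and $E'=E(P',\sigma')$. Then $R(\bar P,\sigma)=R(P',\sigma')$, and $\eps(u)=\eps(N)=\eps(N')$.

\begin{prop}\label{long}
The complex $h_uj_*E$ is isomorphic to $j_!E'$, with $E'$ placed in weight $\eps(N)$.
\end{prop}
\begin{proof}
Translate so that $u\la$ is regular and dominant. Then $\cF=h_uj_*E$ is the localization of $I(\bar P,\sigma)$. This module has the same constituents as $I(P,\sigma)=\Gamma(j_*E')$. So $\cF|_{Q_{L'}}\cong E'$, and the weight is $\eps(N)$ by Proposition \ref{GK}. Moreover $\cF$ and $j_!E'$ have the same length.

The module $I(\bar P,\sigma)$ is a quotient of the standard module $I(P_0,u\gamma)$. So $\cF$ has a unique simple quotient, and that quotient is non-zero on $Q_0$. The adjunction map $j_!E'\to\cF$ is therefore surjective, hence bijective.
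\end{proof}

\subsection{A Mackey formula}
\begin{prop}\label{mackey}
Let $\varphi=j_!E$, and let $y\in W(\la)$ be shortest in $W_LyW_L$. Then $(\varphi,t_y\varphi)$ equals $v^{-\eps(y)}p_y$ if $y\in W_\fa$, and it is $0$ otherwise.
\end{prop}
\begin{proof}
Let $\mathcal E_L\subset\cM_\la$ be the span of the $!$-extensions of connections on $Q_L$. By (C), $e_L$ is the identity on $\mathcal E_L$, and $e_Lj_{0!}\tau\in\mathcal E_L$ for all $\tau$ on $Q_0$. These vectors span $\mathcal E_L$. Indeed, a vector of $\mathcal E_L$ orthogonal to all of them vanishes on $Q_0$ by Lemma \ref{form}(1), and so it is zero. Consequently, for every standard Levi subgroup $L$,
\begin{equation}\label{star}
(e_LY)|_{Q_0}=0\ \Longrightarrow\ Y\perp\mathcal E_L .
\end{equation}

Let $Y$ be a vector on which $t_s=-v^{-1}$ for the simple reflections $s$ of $W_L\cap y^{-1}W_Ly$. Then $e_Lt_yY$ is a combination of the vectors $t_wY$ with $w\in W_Ly$ positive on $\Phi_L^+$. If one such $w$ lies in $W_\fa$, then so does $y$. To see this, note that the shortest element of $(W_L\cap W_\fa)w$ has its inverse positive on $\Phi_L^+$, so it equals $y$. Taking $Y=\varphi$, we get $(\varphi,t_y\varphi)=0$ for $y\notin W_\fa$ from Proposition \ref{GK} and \eqref{star}.

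Now let $y\in W_\fa$. Let $\varphi_y\in\mathcal E_{L_y}$ be the $!$-extension of the restriction of $E$ to $Q_{L_y}$. The difference $\varphi-\varphi_y$ is fixed by $e_{L_y}$. It is a combination of classes $j_!\cF$, with $\cF$ simple on $Q_L$ and zero on $Q_0$. Apply the previous paragraph to $y^{-1}$ and $Y=\varphi-\varphi_y$. By Proposition \ref{GK}, $e_Lt_{y^{-1}}Y$ vanishes on $Q_0$. So \eqref{star} gives
$$
(\varphi,t_y\varphi)=(\varphi_y,t_y\varphi).
$$

The connection $\tau_\gamma$ extends to $Q_{L\cap y^{-1}Ly}$. So $\gamma$ is the Langlands parameter of a finite dimensional representation of $L\cap y^{-1}Ly$. Conjugating by $y$ and translating by $\la-y\la$, we see that $\tau_{y\gamma}$ extends to a connection $E_y$ on $Q_{L_y}$ with twist $\la$. The equivariant local system $E^*\otimes E_y$ comes from $K_\C/(K_y)_\C$, and $T$ acts on its fiber by $\eta_y$.

The vector $t_y\varphi-v^{-\eps(y)}j_!E_y$ is fixed by $e_{L_y}$. It vanishes on $Q_0$ by Proposition \ref{GK}. By \eqref{star} for $L_y$,
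$$
(\varphi_y,t_y\varphi)=v^{-\eps(y)}\,\chi H^*(Q_{L_y},E^*\otimes E_y)\big/\chi H^*(Q_0).
$$
Finally, $Q_{L_y}$ is a bundle over $K_\C/(K_y)_\C$ with fiber $\cB_{L_y}$. So the quotient is $p_y$ by \eqref{molien}.
\end{proof}

\section{The irreducibility criterion for $I(P,\sigma)$}

\begin{theorem}\label{main}
Let $G$ be a connected semisimple Lie group with finite center, $P=LN$ a parabolic subgroup, and $\sigma$ a finite dimensional irreducible representation of $L$.
\begin{enumerate}
\item The representation $I(P,\sigma)$ is irreducible if and only if
$$
\lim_{v\to\infty}R(P,\sigma)\,R(\bar P,\sigma)=1.
$$
\item Let $\la$ be real. Then $I(P,\sigma)$ has a filtration with $k+1$ completely reducible layers, the first and the last non-zero, such that
$$
R(P,\sigma)\,R(\bar P,\sigma)=ab\,v^{2k}\,(1+O(v^{-1})).
$$
Here $a$ and $b$ are the dimensions of the commuting algebras of the first and the last layer. In particular, if the limit is finite, then $I(P,\sigma)$ is completely reducible and the limit is $(\dim\End I(P,\sigma))^2$.
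\end{enumerate}
\end{theorem}
\begin{proof}
We first prove (2). By symmetry we may prove it for $I(\bar P,\sigma)$. Let $w\in W$ be the shortest element with $w\la$ dominant. Let $e$ be the idempotent of the stabilizer of $w\la$, and put $X=h_wj_*E$. By \eqref{RG} and \eqref{realize}, $R\Gamma(X)=I(\bar P,\sigma)$. So the cohomology of $X$ in non-zero degrees has no relevant constituent. The weight filtration of $H^0(X)$ gives a filtration of $I(\bar P,\sigma)$ with completely reducible layers. For relevant $C$, the coefficient of $v^iC$ in $X$ is the multiplicity of $\Gamma(C)$ in the $i$-th layer. Let $i_+$ and $i_-$ be the largest and the smallest weight of a non-zero layer, and put $k=i_+-i_-$. Lemma \ref{form}(4) gives
\begin{equation}\label{two}
(X,eX)\sim a\,v^{2i_+},\qquad(\mathbb DX,e\,\mathbb DX)\sim b\,v^{-2i_-}\qquad(v\to\infty).
\end{equation}

We compute the two norms. Put $m=\eps(N)+n(\la)$. We have $\mathbb DX=t_w\varphi$ with $\varphi=j_!E=e_L\varphi$. The elements $w$ and $x$ invert the same integral roots. So $w=dx$ with $d$ as in Lemma \ref{hecke}, and that lemma turns $e_Lt_{w^{-1}}et_we_L$ into the element $z$ of \eqref{z}. By Proposition \ref{mackey},
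\begin{equation}\label{first}
(\mathbb DX,e\,\mathbb DX)=(\varphi,z\varphi)=v^{-m}R(P,\sigma).
\end{equation}

The element $w$ inverts only roots of $\Phi_N$. Hence $h_u=h_{uw^{-1}}h_w$, and Proposition \ref{long} gives
$$
X=v^{\eps(N)}\,t_{wu^{-1}}\,j_!E'.
$$
The element $wu^{-1}$ inverts exactly the positive roots $\alpha$ with $\ip{u\la}\alpha\le0$. So $wu^{-1}=w''w'$ with lengths adding. Here $w'$ is the shortest element making $u\la$ dominant, and $w''$ is the longest element of the stabilizer of $w\la$. Since $et_{w''}=v^{n(\la)}e$, we get $eX=v^m\,e\,t_{w'}j_!E'$. Formula \eqref{first} for $(P',\sigma')$ now gives
$$
(X,eX)=v^{m}R(\bar P,\sigma).
$$
Together with \eqref{two} and \eqref{first} this proves (2). It also proves (1) for real $\la$, since irreducibility means that $k=0$ and $a=1$.

In general write $\sigma=\sigma_1\otimes e^{i\nu}$, where $\sigma_1$ has real infinitesimal character and $\nu\in\fa^*$. For real $r$ outside a countable set, replacing $i\nu$ by $r\nu$ changes none of the data in Definition \ref{def-R}. It remains to see that the length of $I(P,\sigma)$ is also unchanged. Let $P_1=L_1N_1$ be the parabolic subgroup defined by $\nu$. For $r\in\C$, the constituents of $I(P,\sigma_1\otimes e^{r\nu})$ are those of the modules $I(P_1,U\otimes e^{r\nu})$, where $U$ runs over the constituents of $\Ind_{P\cap L_1}^{L_1}\sigma_1$. For $r=i$ these modules are irreducible. This is the usual reduction to real infinitesimal character \cite[Ch.~XVI]{Kn}. (In the realization \eqref{realize}, no root of $N_1$ is integral, and $j_!=j_*$ because no eigenvalue of the monodromy along a boundary divisor has modulus one. This argument applies to covering groups as well.) Being irreducible for one $r$, they are irreducible for all $r$ outside a countable set.
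\end{proof}

We write $k(P,\sigma)$ for the integer $k$ of the theorem. It is half the degree of $R(P,\sigma)R(\bar P,\sigma)$.

\section{Reduction points, commuting algebras and complementary series}

\subsection{Regular dominant parameters}
Let $d_L(\mu)=\prod_{\beta\in\Phi_L^+}\ip\mu{\beta^\vee}$, and put
$$
c=\sum_{\alpha\in\Phi_N\cap\Phi(\la)}\frac{d_L(s_\alpha\la)}{d_L(\la)}.
$$
The polynomial $d_L$ generates an irreducible representation $F_0$ of $W(\la)$, the Macdonald representation. The sum of all reflections of $W(\la)$ acts on an irreducible representation $F$ by an integer $n_F$, and $c=n_{F_0}+|\Phi_L^+|$. So $c$ is an integer which depends only on the pair $\Phi_L\subset\Phi(\la)$. Let $\sgn_N$ be the sign of $\det\mathrm{Ad}_\fn$. This character of $L$ is trivial exactly when $G/P$ is orientable.

\begin{theorem}\label{regular}
Let $\la$ be real, regular and dominant. Then $k(P,\sigma)\le\eps(N)+c$. The representations $I(P,\sigma)$ and $I(P,\sigma\otimes\sgn_N)$ are both irreducible if and only if
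$$
\eps(N)+c=0.
$$
\end{theorem}
\begin{proof}
Let $w_0$ be the longest element of $W(\la)$. By Lemma \ref{hecke}, the operator $\Theta=t_{u^{-1}}t_u$ acts on $e_L\cM_\la$ as $v^{2|\Phi_L^+|}t_{w_0}^2$. The central element $t_{w_0}^2$ acts by $v^{2n_F}$ on the deformation of $F$ \cite[9.2.2]{GP}. Only the constituents $F$ of $\Ind_{W_L}^{W(\la)}\sgn$ contribute to $e_L\cM_\la$, and they lie below $F_0$ in the two-sided cell order. In terms of Lusztig's function $\mathbf a$ we have $n_F=\mathbf a(F\otimes\sgn)-\mathbf a(F)$. Both $\mathbf a$ and tensoring with $\sgn$ reverse the order. For these facts see \cite[Ch.~4, 5]{L1} and \cite{Ge}. Hence $n_F\le n_{F_0}$, and the eigenvalues of $\Theta$ are powers $v^{2i}$ with $i\le c$. The same holds for the self-adjoint operator $t_ut_{u^{-1}}$ on $e_{L'}\cM_{u\la}$, which is conjugate to $\Theta$.

Put $\varphi=j_!E$ and $\varphi'=j_!E'$. In the proof of Theorem \ref{main} we now have $e=1$, $i_-=0$ and $X=j_*E=v^{\eps(N)}t_{u^{-1}}\varphi'$. So for large $v$,
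$$
a\,v^{2k}\sim(X,X)\le v^{2(\eps(N)+c)}(\varphi',\varphi')\sim v^{2(\eps(N)+c)}.
$$
This proves the bound on $k$. If $\eps(N)+c=0$, it shows that $j_*E$ is simple. Exchanging $P$ and $P'$ and translating, we see that $j_*E'$ is then simple too.

Conversely, suppose that $j_*E$ and $j_*E'$ are simple. Then they equal $\varphi$ and $\varphi'$. Applying Proposition \ref{long} twice gives $\Theta\varphi=v^{-2\eps(N)}\varphi$. So $\varphi$ involves only those $F$ with $n_F+|\Phi_L^+|=-\eps(N)$. Specializing to $v=1$ we obtain
$$
\sum_{\alpha\in\Phi_N\cap\Phi(\la)}h_{s_\alpha}\varphi=-\eps(N)\varphi .
$$
At $v=1$ the $h_w$ multiply as in $W$. So by \eqref{RG} they all preserve the Euler characteristic of $R\Gamma$. By Bott's theorem on $\cB_L$, the virtual $K$-module attached to $h_{s_\alpha}\varphi$ is then induced from a virtual $(K\cap L)$-module of dimension $\dim\sigma\cdot d_L(s_\alpha\la)/d_L(\la)$. A virtual $(K\cap L)$-module which induces to zero has dimension zero; to see this, pair the induced character with a non-negative class function supported near the identity. Hence $c=-\eps(N)$.

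It remains to show that $j_*E'$ is simple if and only if $I(P,\sigma\otimes\sgn_N)$ is irreducible. Let $\sigma_-$ be a translate of $\sigma$ which is regular and dominant for $\bar P$. Then $j_*E'$ is simple if and only if $I(P,\sigma_-)$ is irreducible. Passing to the contragredient, this holds if and only if $j_*E(P,\sigma_-^*)$ is simple. Now $e^{2\rho_N}$ is the product of $\sgn_N$ and a character in $\Z\Phi$. Comparing fibers, we see that $E(P,\sigma_-^*)$ is a translate of the connection dual to $E(P,\sigma\otimes\sgn_N)$. Verdier duality finishes the proof.
\end{proof}

\subsection{The scalar series}
In this subsection $\sigma=\delta\otimes e^\nu$, where $\delta$ is an irreducible representation of $M/M^0$ and $\nu\in\fa^*$ is real. Thus $\la=\rho_L+\nu$, where $\rho_L$ is the half sum of $\Phi_L^+$. Among the parabolic subgroups with Levi factor $L$ we choose $P$ so that $\ip\nu\alpha\ge0$ for $\alpha\in\Phi_N$. Let $w$ be the shortest element of $W$ with $w\la$ dominant.

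The vanishing statement in the next lemma is known \cite{Bi,DM}. The comparison of lengths in the proof goes back to Vogan \cite{Vo}.

\begin{lemma}\label{fair}
Let $\cF$ be a $\cD_\la$-module which is a pullback along $\pi$. Then $R\Gamma(h_w\cF)\to R\Gamma(t_w\cF)$ is an isomorphism, and $\cF$ has no higher cohomology. If $\cF$ is equivariant and pure of weight $i$, then all relevant constituents of $h_w\cF$ have weight $i$.
\end{lemma}
\begin{proof}
Filter the kernel of $t_w$ by Bruhat cells. This shows that the cone of $h_w\cF\to t_w\cF$ is built from the objects $h_y(\cF\otimes\cO(\beta))$, where $y<w$ and $\beta=y^{-1}w\la-\la\in\Z\Phi$. Here $\beta$ is a non-zero sum of positive roots, and $|\la+\beta|=|\la|$. Write $\beta=\beta_1+\beta_2$, with $\beta_1$ in the span of $\Phi_L$ and $\beta_2$ orthogonal to it. If $\beta_2=0$, then $|\rho_L+\beta|>|\rho_L|$, which is impossible. So $\beta_2\neq0$. Since $\ip\nu\beta\ge0$, we get $|\nu+\beta_2|>|\nu|$, and therefore $|\rho_L+\beta_1|<|\rho_L|$. The $\Phi_L$-integral weight $\la+\beta$ is thus singular for $\Phi_L$. By \eqref{RG} and Bott's theorem on the fibers of $\pi$, the cone is killed by $R\Gamma$.

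The map $p_1$ is affine. So $h_w\cF$ lies in degrees $\ge0$ and $t_w\cF$ lies in degrees $\le0$. If $\cF$ is pure of weight $i$, they have weights $\le i$ and $\ge i$ respectively. The other claims follow.
\end{proof}

Consider the Knapp--Stein operator
$$
J(s):I(P,\delta\otimes e^{\nu+s\rho_N})\to I(\bar P,\delta\otimes e^{\nu+s\rho_N}).
$$
On each $K$-isotypic component it has elementary divisors $s^i$ at $s=0$. The \emph{depth} of $J$ at $\nu$ is the difference between the largest and the smallest $i$ that occur on any component. Depth zero means that the leading Laurent coefficient of $J(s)$ is bijective.

\begin{theorem}\label{scalar}
Write $k(\nu)=k(P,\delta\otimes e^\nu)$.
\begin{enumerate}
\item The depth of $J$ at $\nu$ is $k(\nu)$.
\item We have $k(0)=0$. The commuting algebra of $L^2(G/P,\delta)$ has dimension
$$
\lim_{v\to\infty}\big(R(P,\delta\otimes 1)\,R(\bar P,\delta\otimes 1)\big)^{1/2}.
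$$
\item If $\xi\in\fa^*$ is the highest weight of a finite dimensional $K$-spherical representation, then $k(\nu+\xi)\ge k(\nu)$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma \ref{fair}, the weights of the non-zero layers in the proof of Theorem \ref{main} form the set
$$
S=\{i:\Gamma(\Gr_i^Wj_*E)\ne0\}.
$$
The set $Q_L$ is the preimage of the parabolic subalgebras $\mathfrak q$ which are opposite to $\theta\mathfrak q$. Its complement is the zero set of a $K_\C$-invariant section $f$ of $\cO(4\rho_N)$, namely the determinant of the Killing form between the two nilradicals. Let $E_s=f^{s/4}E$, with coefficients in $\C[s]/(s^n)$, $n\ge1$. By the theorem of Beilinson and Bernstein \cite{BB3}, in the form given in \cite{DV1}, the Jantzen filtration of $j_*E$ defined by the map $j_!E_s\to j_*E_s$ is the weight filtration. By Lemma \ref{fair}, $\Gamma$ is exact on these modules and their subquotients. Hence, as $n\to\infty$, the map $\Gamma(j_!E_s)\to\Gamma(j_*E_s)$ has the elementary divisors $s^i$, $i\in S$.

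We identify this map with $J(s)$. Formula \eqref{RG} holds functorially for monodromic modules \cite{BG}, \cite[\S3]{DM}. The isomorphisms of Proposition \ref{long} and Lemma \ref{fair} are given by natural maps, so they extend to $E_s$ by induction on $n$. Hence
$$
\Gamma(j_!E_s)\cong R\Gamma(t_wj_!E_s)\cong R\Gamma(h_{wu^{-1}}j_*E'_s)\cong I(P,\delta\otimes e^{\nu+s\rho_N}).
$$
By \eqref{realize}, $\Gamma(j_*E_s)$ is the module induced from $\bar P$. These families are generically irreducible, so our map is a multiple of $J(s)$ by an element of $\C((s))$. This proves (1).

For $\nu=0$ and imaginary $s$, the operator $J(s)$ is a scalar multiple of a unitary operator \cite{KS}. So its depth is zero, and (2) follows from Theorem \ref{main}(2).

In (3) the spherical vector is an invariant section of $\cO(\xi)$ without zeros on $Q_L$. So passing from $\nu$ to $\nu+\xi$ tensors $j_*E$ with $\cO(\xi)$. This line bundle is globally generated, so the set $S$ can only grow.
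\end{proof}

\begin{rema}
Let $P$ be maximal, and let $D$ be the set of $\nu>0$ at which $J$ has positive depth. Fix $\xi\neq0$ as in (3). Outside finitely many classes of $\nu$ modulo $\xi$, no root of $N$ is integral and all $\eps_\alpha$, $\alpha\in\Phi_N$, vanish; there $k(\nu)=0$. So $D$ is a finite union of progressions $\nu_i+\Z_{\ge0}\,\xi$. If $G/P$ is orientable, the classes that occur are exactly those with $\eps(N)+c>0$. This follows from Theorem \ref{regular}, because $j_*E$ has a simple socle. The initial terms $\nu_i$ are found from finitely many evaluations of Definition \ref{def-R}.

Suppose that $L^2(G/P,\delta)$ is irreducible and that $J$ defines invariant Hermitian forms. Then these forms are definite for $0\le\nu<\min D$, and they degenerate at $\min D$. This determines the complementary series issuing from $\nu=0$.
\end{rema}

\section{Some special cases}

We evaluate the formulas in a few cases where they can be compared with known results. In an expansion of $z$ we abbreviate $e_Lt_ye_L$ to $t_y$.

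\subsection{Heisenberg parabolic subgroups of Hermitian groups}
Let $G$ be Hermitian of rank at least two with $\fg_\C$ simply laced, and let $I(\nu)$ be the series of \cite{Z2}, in the parameter used there. The manifold $G/P$ is orientable. The only real root in $\Phi_N$ is the root $\alpha$ of the center of $\fn$. The other roots of $N$ are integral exactly when $\nu\in2\Z$.

If $\nu\notin\Z$, then $\eps(N)=c=0$. If $\nu$ is odd, then $\eps(N)=-1$ and $c=1$. If $\nu$ is even, then $\eps(N)=1$ and $c=\mathbf a(F_0\otimes\sgn)\ge0$. By Theorem \ref{regular}, the large reduction points are the even integers, in agreement with \cite{Z2}.

\subsection{$G=Sp(r,\mathbb R)$, $G/P=\mathbb P(\mathbb R^{2r})$, $r\ge2$}
Let $\sigma$ be trivial. Then $\la=(0,r-1,\dots,1)$, $x=s_{r-1}\cdots s_1$ and $W_{x\la}=\{1,s_r\}$. The element $t_{x^{-1}}t_x$ equals $1+(v-v^{-1})\sum_{j=2}^rt_{(1j)}$. With $y=x^{-1}s_rx$ this gives
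$$
(1+v^2)z=1+v(1-v^{2-2r})\,t_{s_1}+v\,t_y .
$$
Here $\eps_\alpha=-(-1)^{\ip\la{\alpha^\vee}}$, so $\eps(y)=\eps(N)=(-1)^r$. Also $p_y=p_1$. If $r$ is even, then $p_{s_1}=0$ and $R(P,\sigma)=2v^2p_1/(1+v^2)$. If $r$ is odd, then $\eps(s_1)=-1$, $p_{s_1}\to1$, and
$$
R(P,\sigma)=p_1+\frac{v^2(1-v^{2-2r})}{1+v^2}\,p_{s_1}.
$$
In both cases $R(P,\sigma)=R(\bar P,\sigma)\to2$. So $L^2(G/P)$ is a sum of two inequivalent irreducible representations, as in \cite{KOP}. In particular the midpoint of the interval given for this group in the May 2021 version of \cite{Z2} is a reduction point.

\subsection{Two real forms of $\mathfrak{so}(5,\C)$}
Let $G=SO_0(4,1)$ or $SO_0(3,2)$. Let $P$ be the stabilizer of an isotropic line, and let $\sigma$ be trivial on $M$ with $\la=(\frac12,\frac12)$. For $P$ we have $x=1$ and $(1+v^2)z=1+vt_{s_1}$. For $\bar P$ we have $x=s_2s_1$ and $et_xe_L=-t_{w_0}ee_L$. Since $t_{w_0}^2ee_L=ee_L$, the element $z$ is the same. For both groups $\eps(N)=n(\la)=1$.

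For $SO_0(4,1)$ the element $s_1$ is not in $W_\fa$. Both functions $R$ tend to $1$, and the representation is irreducible. For $SO_0(3,2)$ the element $s_1$ contributes, with $\eps(s_1)=-1$ for $P$ and $\eps(s_1)=1$ for $\bar P$. The product is asymptotic to $2v^2$. So there are three constituents in two layers; cf.\ \cite{HT}.

\subsection{The Knapp--Stein formula}
Let $G$ be split and linear, $P=P_0$, $\la=0$ and $\sigma|_M=\delta$. Then $z_y=v^{\ell(y)}/\sum_Wv^{2\ell(w)}$ and $\eps_\alpha=-\delta(m_\alpha)$. Moreover $p_y$ is $1$ on the stabilizer $W_\delta$ of $\delta$ and $0$ elsewhere. Let $W^0_\delta$ be the Weyl group of the roots with $\delta(m_\alpha)=1$. In the limit, $R(P,\sigma)$ counts the $y\in W_\delta$ which invert all positive roots of this kind. Theorem \ref{scalar}(2) thus gives the dimension $|W_\delta/W_\delta^0|$ found in \cite{KS}.

\end{document}
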